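\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\J}{\mathcal J}
\newcommand{\I}{\mathcal I}
\newcommand{\M}{\mathcal M}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Z}{\mathcal Z}
\renewcommand{\H}{\mathcal H}
\newcommand{\R}{\mathbb R}
\newcommand{\U}{\mathbf U}
\newcommand{\xx}{\mathbf x}
\newcommand{\mm}{\boldsymbol\mu}
\newcommand{\La}{\Lambda}
\newcommand{\de}{\delta}
\newcommand{\e}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\pa}{\partial}
\newcommand{\cc}{\subset\subset}
\newcommand{\Div}{{\rm div}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\spt}{{\rm spt}\,}
\newcommand{\cl}{{\rm cl}\,}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
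\numberwithin{equation}{section}

\title[Min-max theory for soap films]{Min-max theory for soap films with Plateau borders, \\ and equal-pressure foams in closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We develop a min-max theory for soap films with junctions, in the capillarity model of King, Maggi and Stuvard. It shows that every closed Riemannian manifold of dimension between $3$ and $7$ contains equilibrium foams with arbitrarily many chambers, all at the same pressure. These foams consist of minimal films attached tangentially to Plateau borders. If the Ricci curvature is positive, every number of chambers occurs. We also construct, in every such manifold, foams with prescribed unequal pressures.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
A soap film separating several chambers of air at the same pressure is made of minimal hypersurfaces joined along singular edges. Two chambers need no edges, and the min-max theory of Almgren, Pitts, Schoen and Simon \cite{Pi,SS} finds a closed minimal hypersurface in every closed manifold. For films with junctions, the general existence theorems are based on minimization \cite{Alm,Tay,HP,DGM}. This method is unsuited to closed films with chambers at equal pressure. Without volume constraints the chambers disappear. With them, the pressures are Lagrange multipliers and cannot be chosen. Beyond the one-dimensional case of geodesic nets, see e.g.\ \cite{HM}, we know of no min-max theory that produces films with junctions and describes their structure.

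\medskip

King, Maggi and Stuvard \cite{KMS} proposed to model a soap film by a region of liquid $E$ together with a set $K\supset\pa E$, where $K\setminus\pa E$ represents films of zero thickness. Their energy is
\begin{equation}\label{energy}
\F=\H^n(\pa^*E)+2\,\H^n(K\setminus\pa^*E)\,,
\end{equation}
and their equilibrium equation, for a constant $\lambda$ and all vector fields $X$, is
\begin{equation}\label{EL}
\lambda\int_{\pa^*E}X\cdot\nu_E=\int_{\pa^*E}\Div^KX+2\int_{K\setminus\pa^*E}\Div^KX\,.
\end{equation}
When $\lambda<0$, junctions are replaced by concave channels of liquid, the {\it Plateau borders}. Minimizers of \eqref{energy} and their dry limits have since been studied in depth, see \cite{MNR1,MNR2,We}.

\medskip

The purpose of this paper is to show that the same model has a min-max theory. Informally, our results are the following. They hold in closed manifolds of dimension $3\le n+1\le 7$.

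\medskip

\noindent{\bf Min-max values are attained (Theorem \ref{thm minmax})}: {\it Every non-trivial min-max value of the capillarity energy is attained by an equilibrium which, near every point, is a finite stack of $C^{1,\alpha}$ sheets.}

\medskip

\noindent{\bf Foams with given pressures (Theorems \ref{thm equal} and \ref{thm prescribed})}: {\it For $-\lambda\ge C\,N^{1/(n+1)}$, equation \eqref{EL} has a solution with at least $N-C\,N^{1/(n+1)}$ chambers and area at most $C\,N^{1/(n+1)}$. There are exactly $N$ chambers if $\Ric>0$. For non-resonant unequal pressures there are exactly $N$ chambers in any manifold.}

\medskip

\noindent{\bf The dry limit (Theorem \ref{thm dry})}: {\it As $\lambda\to-\infty$, the equal-pressure foams converge to stationary rectifiable varifolds.}

\begin{example}[Why the liquid is needed]
Take a planar network with two $120^\circ$ junctions joined by a segment of length $t$, and multiply it by $\R^{n-1}$. The result is a stable film obeying Plateau's laws. As $t\to0^+$ it converges to two hyperplanes crossing at $60^\circ$. Thus Plateau's laws are lost in limits of stable dry films, and such limits are what min-max provides. For wet films with $\lambda$ fixed, the boundary of each chamber has mean curvature bounded by $|\lambda|$, and no corner can form.
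\end{example}

\begin{example}[Chambers can collapse too]\label{ex collapse}
Parallel flat tori cut a flat torus into slabs at equal pressure. If two of them come together, a chamber disappears while its area is still counted. A min-max theory has to allow such gaseous layers of zero thickness, and then exclude or count them.
\end{example}

\subsection{Statements of the results}
Throughout, $(M,g)$ is a smooth, closed, connected Riemannian manifold of dimension $n+1$, with $2\le n\le6$.

\medskip

\noindent{\bf Clusters and equilibrium foams}: A {\bf cluster} is a list $\U=(U_1,\dots,U_N)$ of disjoint sets of finite perimeter, called chambers. Its liquid is $E=M\setminus\bigcup_iU_i$. With $K=\bigcup_i\pa^*U_i$, the energy \eqref{energy} is $\F(\U)=\sum_iP(U_i)$.

In view of Example \ref{ex collapse} we also consider {\bf pairs} $(\U,\mm)$, where $\mm=(\mu_1,\dots,\mu_N)$ is a list of Radon measures. Let $w_i$ and $q_i$ be positive $C^2$ functions on $M$, called tensions and pressures. Pressures are measured relative to the liquid. A pair is {\bf layered} in an open set $A$ if each point of $A$ has a coordinate neighborhood $D\times(-1,1)$, with $D$ an $n$-disk, and functions
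\[
-1<u_1\le\dots\le u_m<1\,,\qquad m\ge0\,,\qquad u_a\in W^{2,s}(D)\quad\forall s<\infty\,,
\]
whose graphs (the {\bf sheets}) cut it into $m+1$ {\bf layers} with the following properties.
\begin{enumerate}
\item[(L1)] The layers are alternately liquid and gaseous, and each gaseous layer has a label $i\in\{1,\dots,N\}$. In the neighborhood, $U_i$ is the union of the layers labeled $i$, and $\mu_i$ is the sum of the area measures of the sheets bounding them (the $i$-sheets).
\item[(L2)] On an $i$-sheet, let $\nu$ be the unit normal pointing out of the gas and let $H=\Div\,\nu$. At a.e.\ point where the adjacent liquid layer has positive thickness,
\begin{equation}\label{free}
w_i\,H+\pa_\nu w_i=q_i\,.
\end{equation}
At a.e.\ point where it has zero thickness, the gaseous layer beyond it has a label $j\ne i$, and
\begin{equation}\label{film}
(w_i+w_j)\,H+\pa_\nu(w_i+w_j)=q_i-q_j\,.
\end{equation}
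\end{enumerate}
An {\bf equilibrium foam} with constant pressures $p_1,\dots,p_N$ is a cluster that is layered in $M$ with $\mu_i=\H^n\llcorner\pa^*U_i$, $w_i=1$ and $q_i=p_i$. Its sheets are $C^{1,\alpha}$ for all $\alpha<1$, and they can only meet tangentially. If all the $p_i$ equal $\La$, then \eqref{EL} holds with $\lambda=-\La$, and the films are minimal. We say that the foam {\bf has Plateau borders} if films attach to the liquid, that is, if $\cl E$ meets the support of $\H^n\llcorner(K\setminus\pa^*E)$.

\medskip

\noindent{\bf The min-max theorem}: For a pair, set $\xx=(\mu_1(M),\dots,\mu_N(M),|U_1|,\dots,|U_N|)$. For a cluster, $\mu_i(M)$ means $P(U_i)$. We consider energies $\G=\Psi(\xx)$, where $\Psi$ is smooth on $[0,\infty)^N\times[0,|M|]^N$, has bounded first and second derivatives, and satisfies
\[
\sigma_i:=\pa_i\Psi\ge1\,,\qquad \pi_i:=-\pa_{N+i}\Psi>0\,.
\]
The model case is $\G=\F-\sum_ip_i|U_i|$. We metrize clusters by
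\[
d(\U,\U')=\sum_i|U_i\Delta U_i'|+\|V_i-V_i'\|\,,
\]
where $V_i$ is the varifold of $\pa^*U_i$ and $\|\cdot\|$ is the bounded Lipschitz norm. Fix a continuous map $\gamma$ from $Q=[0,1]^k$ to clusters. A {\bf $\de$-family} is a map $\Phi$ from $Q$ to clusters, equal to $\gamma$ on $\pa Q$, such that each point of $Q$ has a neighborhood whose image has diameter less than $\de$. The {\bf width} is
\[
W=\lim_{\de\to0^+}\inf\Big\{\sup_Q\G\circ\Phi:\mbox{$\Phi$ is a $\de$-family}\Big\}\,.
\]

\begin{theorem}[Min-max values are attained]\label{thm minmax}
If $W>\max_{\pa Q}\G\circ\gamma$, then there is a pair with $\Psi(\xx)=W$ which is layered in $M$, with constant tensions $\sigma_i(\xx)$ and pressures $\pi_i(\xx)$.
\end{theorem}

\noindent{\bf Existence of foams}: Our main application is the following.

\begin{theorem}[Equal-pressure foams]\label{thm equal}
There is $C=C(M,g)$ such that, for every $N\ge2$ and $\La\ge C\,N^{1/(n+1)}$, there is an equilibrium foam $\U=(U_1,\dots,U_N)$ with all pressures equal to $\La$ and with these properties:
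\begin{enumerate}
\item[(i)] $\F(\U)+\La\,|E|\le C\,N^{1/(n+1)}$;
\item[(ii)] at least $N-C\,N^{1/(n+1)}$ chambers satisfy $\H^n(\pa^*U_i\cap\pa^*E)>0$;
\item[(iii)] if $\Ric>0$, then all $N$ chambers are non-empty, and $|E|>0$ when $N\ge3$;
\item[(iv)] if $|E|>0$, then the foam has Plateau borders.
\end{enumerate}
\end{theorem}

\begin{remark}
A non-empty chamber has perimeter at least $c\,\La^{-n}$, see \eqref{mass}. Hence, for large $N$, (i) and (ii) force $\La\ge c\,N^{1/(n+1)}$, and the range of $\La$ is optimal up to the constant. When $M$ is a flat $3$-torus one gets periodic foams in $\R^3$, for every lattice.
\end{remark}

Pressures $p_1,\dots,p_N$ are {\bf non-resonant} if $p_i+p_j\ne2p_l$ whenever $l\notin\{i,j\}$, the case $i=j$ included. The next result is a many-chamber counterpart of the existence theorem of Zhou and Zhu \cite{ZZ} for hypersurfaces of constant mean curvature.

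\begin{theorem}[Prescribed pressures]\label{thm prescribed}
There is $C=C(M,g)$ with the following property. Let $N\ge2$, let $p_1,\dots,p_N$ be non-resonant, and set $\omega=\max p_i-\min p_i$. If $\min p_i\ge C\,(N^{1/(n+1)}+\omega)$, then there is an equilibrium foam with these pressures, with $N$ non-empty chambers, and with
\[
\F(\U)+|E|\,\max p_i\le C\,\big(N^{1/(n+1)}+\omega\big)\,.
\]
\end{theorem}

\noindent{\bf Convergence to dry films}: The last theorem applies to the foams of Theorem \ref{thm equal}, with $N$ fixed and large.

\begin{theorem}[The dry limit]\label{thm dry}
Let $\U^h$ be equilibrium foams with equal pressures $\La_h\to\infty$, with $K_h\ne\emptyset$, and with $\F(\U^h)+\La_h|E_h|$ bounded. Along a subsequence, $\La_h|E_h|\to0$, the varifolds $\sum_iV_i^h$ converge to a non-zero stationary rectifiable varifold $V$, and $K_h\cup E_h\to\spt V$ in Hausdorff distance.
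\end{theorem}

\begin{remark}
We do not claim that $V$ obeys Plateau's laws, or that all chambers survive in the dry limit. We also do not prove that chambers are connected. Wire frames and dimensions $n\ge7$ are not treated.
\end{remark}

\noindent{\bf Proofs}: The deformation argument for Theorem \ref{thm minmax} adapts the pull-tight and combinatorial arguments of Pitts \cite{Pi}, see also \cite{CD}. Pitts then proves regularity by gluing minimizing replacements through unique continuation. This is unavailable for \eqref{free}--\eqref{film}, which is a problem of obstacle type. Obstacle problems also arise in the min-max theory of isotopies \cite{SaS,WZ}, where Wang and Zhou use chains of replacements. Here we add to the energy a quadratic penalty which forces the replacements to converge back to the min-max limit. Regularity then follows from compactness, and nothing has to be glued. Penalties of this kind are familiar from smooth variational principles \cite{BP} and from \cite{CL}. That each chamber of a wet minimizer almost minimizes perimeter is due to Maggi, Novack and Restrepo \cite{MNR1}; we reprove it for unequal tensions. Pairs of varifolds and sets, and energies that are nonlinear in the volume, appear in \cite{WZ,MZ}.

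For Theorems \ref{thm equal} and \ref{thm prescribed} we use an $(N-1)$-parameter family with sublinear area, modeled on the sweepouts of Guth \cite{Gu}. The main issue is to keep every chamber present. We reward clusters having a chamber of very small perimeter. This only increases the tension of that chamber, so it creates no new equilibria with $N$ chambers. Struwe's monotonicity trick \cite{St} then gives a critical point that does not collect the reward. Collapsed chambers are few, because each costs a fixed amount of area. When $\Ric>0$ we exclude them by perturbing the pressures and linearizing, in the spirit of Zhou \cite{Zh}.

\section{Layered pairs: compactness, point singularities and stacks}

Section \ref{sec notation} fixes the notation and the classical results we use. Sections \ref{sec compact} and \ref{sec points} contain the regularity theory of stable pairs. Section \ref{sec stacks} describes collapsed gaseous layers.

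\subsection{Notation and terminology}\label{sec notation}
We fix $R_0>0$ much smaller than the injectivity radius, and write $\mu=\sum_i\mu_i$. For a layered pair, $V_i$ is the varifold of the $i$-sheets. Set $A(x;r,R)=B_R(x)\setminus\cl B_r(x)$. A $J$-tuple of concentric annuli $A(x;r_a,R_a)$ is {\bf admissible} if $100\,R_a<r_{a+1}$ for all $a<J$ and $R_J<R_0$. We use the following facts.

\begin{enumerate}
\item[(F1)] \cite{All} If an $n$-varifold $V$ has mean curvature bounded by $\La$ in $B_R(x)$, $R\le R_0$, then $e^{C(1+\La)r}r^{-n}\|V\|(B_r(x))$ is non-decreasing for $r<R$. If the density is positive a.e., then $V$ is rectifiable. If $V$ is integral with density one at $x$, then $\spt V$ is a $C^{1,\alpha}$ hypersurface near $x$.
\item[(F2)] \cite{Sim,SS} For $2\le n\le6$, a smooth, properly embedded, stable minimal hypersurface is flat if it is a cone in $\R^{n+1}\setminus\{0\}$, or if it is complete in $\R^{n+1}$ with Euclidean area growth.
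\item[(F3)] \cite{Ta,Simm} Let $n\le6$. If $P(U)\le P(F)+C\,r^{n+1}$ whenever $U\Delta F\cc B_r(x)\subset A$ and $r\le r_0$, then, up to a null set, $U$ is an open set with $C^1$ boundary in $A$.
\end{enumerate}
By (F1) there is $c_0=c_0(M,g)>0$ such that, for pairs layered in $M$ and $\La\ge1$,
\begin{equation}\label{mass}
\mu_i\ne0\ \mbox{ and }\ |H|\le\La\mbox{ on the $i$-sheets}\quad\Longrightarrow\quad\mu_i(M)\ge c_0\,\La^{-n}\,.
\end{equation}

In coordinates $(x,z)$ the area of a graph is $\int\mathcal A(x,u,\nabla u)\,dx$. We denote its first variation by $\langle\M u,\zeta\rangle$. If $u\in W^{2,s}$, then $\M u$ is the volume density times the mean curvature for the upward normal. If $u\in C^1$ and $\M u\in L^\infty$, then $u\in W^{2,s}_{\rm loc}$ for all $s<\infty$, with interior estimates \cite{GT}. For $u,v\in C^1$ and $f=v-u$ we have
\begin{equation}\label{linear}
\langle\M v-\M u,\zeta\rangle=\int\mathbf a\nabla f\cdot\nabla\zeta+\mathbf b\cdot\nabla(f\zeta)+\mathbf c\,f\zeta\,,
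\end{equation}
where $\mathbf a>0$, $\mathbf b$, $\mathbf c$ are the averages of $\mathcal A_{\xi\xi}$, $\mathcal A_{\xi z}$, $\mathcal A_{zz}$ along the segment from $u$ to $v$. On a connected domain, the weak Harnack inequality gives
\begin{equation}\label{mp}
u\le v\,,\quad\M u\le\M v\qquad\Longrightarrow\qquad u\equiv v\ \mbox{ or }\ u<v\,.
\end{equation}

\subsection{Compactness of stable pairs}\label{sec compact}
A pair is {\bf $\kappa$-stable} in $A$ if it is layered in $A$, its local descriptions can be chosen so that the ordered lists of sheets and labels agree on overlaps (up to reversal), and
\begin{equation}\label{stable}
\frac{d^2}{dt^2}\Big|_{t=0}\sum_i\Big(\int w_i\,d\|(\vphi_t)_\#V_i\|-\int_{\vphi_t(U_i)}q_i\Big)\ge-\kappa\Big(\int|X|+|\nabla X|\,d\mu\Big)^2
\end{equation}
for the flow $\vphi_t$ of every smooth field $X$ with compact support in $A$. The sheets then glue into an immersed hypersurface $\Sigma$. For $x\in\Sigma$, let $\rho(x)$ be the supremum of the $r\le R_0$ such that $B_{2r}(x)\subset A$ and a neighborhood of $x$ in $\Sigma$ is, in normal coordinates, a graph with slope at most $1$ over the disk of radius $r$ in $T_x\Sigma$.

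Pairs converge {\bf sheetwise} if each point has a coordinate neighborhood in which they are eventually layered with the same list of labels, and the functions $u_a$ converge in $C^1$ and weakly in every $W^{2,s}$.

\begin{lemma}[Compactness]\label{lemma compact}
Consider a sequence of $\kappa$-stable pairs in $A$ with bounded masses, whose tensions and pressures converge in $C^2(M)$ to positive functions. Then a subsequence converges sheetwise to a $\kappa$-stable pair with the limit tensions and pressures.
\end{lemma}

\begin{proof}
By (L2), $H$ is uniformly bounded.

\medskip

\noindent{\it Step one}: We prove the lemma assuming that $\rho$ is locally uniformly bounded below. Near a point $x$, the mass bound shows that $\Sigma$ consists of a bounded number of graphs. These satisfy uniform $W^{2,s}$ estimates, so they converge along a subsequence. We shrink the neighborhood to discard those whose limit misses $x$. The remaining limits are tangent at $x$, since sheets never meet transversally. Hence they and their approximations are graphs over one disk. The order of two approximating graphs is locally constant, by the compatibility of the local descriptions, and so it is constant. After fixing the labels along a subsequence we obtain (L1) in the limit, with compatible descriptions.

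To check (L2), define $\theta=q_i-w_iH-\pa_\nu w_i$ on each $i$-sheet, as a function on $D$. By (L2), the two sheets of a liquid layer have the same $\theta$. Moreover $\theta=0$ a.e.\ where that layer has positive thickness, and $\theta=0$ a.e.\ in $D$ if its two sheets have the same label. These three properties pass to weak limits. They give \eqref{free} at once. Where the two limit sheets coincide, their normals and mean curvatures are a.e.\ opposite. Equating the two expressions for $\theta$ gives \eqref{film}. If the labels were equal, adding the two expressions would give $q_i=0$, which is excluded. Finally, \eqref{stable} passes to the limit.

\medskip

\noindent{\it Step two}: Rescale the pairs by factors $1/r_h\to\infty$, in normal coordinates around points $x_h$. Suppose that in an open set $\Omega\subset\R^{n+1}$ the rescaled masses are locally bounded, and the rescaled $\rho$ is locally bounded below. We claim that, along a subsequence, the sheets converge in $C^1$, with multiplicities, to a smooth embedded stable minimal hypersurface of $\Omega$.

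Indeed, as in step one, the sheets converge to locally ordered graphs. These are minimal, so by \eqref{mp} they are locally disjoint or equal. Now test \eqref{stable} with $X=r_hY(\cdot/r_h)$ and divide by $r_h^n$. The right-hand side becomes ${\rm O}(r_h^n)$. The pressures, the derivatives of the $w_i$ and the curvature of $M$ contribute ${\rm O}(r_h)$. Thus the second variation of area is non-negative in the limit, with a positive constant weight on each component. This proves the claim.

\medskip

\noindent{\it Step three}: We show that for each $\Theta$ there is $c>0$ such that every pair of the sequence satisfies
\begin{equation}\label{radius}
B_R(x)\subset A\,,\quad R\le R_0\,,\quad\mu(B_R(x))\le\Theta R^n\quad\Longrightarrow\quad\rho\ge c\,R\ \mbox{ in }B_{R/4}(x)\,.
\end{equation}
Together with step one, this proves the lemma. If \eqref{radius} fails, then along a sequence of pairs and balls the supremum of ${\rm dist}(\cdot,\pa B_{R/2}(x))/\rho$ over $\Sigma\cap B_{R/2}(x)$ tends to infinity. Pick $x_h$ where the ratio is at least half of the supremum, and set $r_h=\rho(x_h)$. After rescaling by $1/r_h$, we have $\rho\ge1/4$ on balls exhausting $\R^{n+1}$, and the area ratios are bounded by (F1). By step two and (F2), the limit is a union of hyperplanes. The $C^1$ convergence then gives $\rho(x_h)\ge2r_h$ for large $h$, a contradiction.
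\end{proof}

\subsection{Point singularities}\label{sec points}

\begin{lemma}[Removability]\label{lemma points}
If a pair is $\kappa$-stable in $A(x;r,R)$ and $\mu(B_r(x))\le\Theta r^n$ for every $r\in(0,R)$, then it is layered in $B_R(x)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lemma compact} and a diagonal argument, the pair is $\kappa$-stable in the punctured ball. We may assume $x\in\spt\mu$. Since $n\ge2$, the mass bound and a cut-off argument show that $\sum_iV_i$ has bounded mean curvature across $x$. Its tangent varifolds at $x$ are therefore non-zero cones. By \eqref{radius} and step two above, each of them is smooth, embedded and stable away from the origin. By (F2) it is a multiple of a single hyperplane.

Hence, for all small $r$, the sheets in $A(x;r,4r)$ are ordered graphs with slope ${\rm o}(1)$ over an annular region of a hyperplane. Matching them on overlapping annuli, we obtain ordered labeled hypersurfaces $\Sigma_1,\dots,\Sigma_m$ in a punctured ball. Each has density one at $x$ and, as above, bounded mean curvature across $x$. By (F1) each extends through $x$ as a $C^{1,\alpha}$ hypersurface, which is then $W^{2,s}$. They have the same tangent plane at $x$, so they are ordered graphs near $x$.
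\end{proof}

A pair has {\bf property $({\rm S})_{J,\kappa}$} if it is $\kappa$-stable in at least one annulus of every admissible $J$-tuple.

\begin{lemma}\label{lemma global}
Let $(\U^h,\mm^h)$ have property $({\rm S})_{J,\kappa}$, with constant tensions and pressures converging to positive limits. Assume $\mu^h(B_r(x))\le\Theta r^n$ for all $x$, $r$ and $h$. Then a subsequence converges weakly to a pair that is layered in $M$, and the convergence is sheetwise outside a finite set.
\end{lemma}

\begin{proof}
Consider the countable family of annuli with rational radii and centers in a countable dense set. We pass to a weakly convergent subsequence such that, in each of these annuli, the pairs are either $\kappa$-stable for all large $h$, or not $\kappa$-stable for all large $h$. Call any annulus good if the pairs are $\kappa$-stable in it for all large $h$.

Each $x\in M$ has a radius $R_x$ such that $A(x;r,R_x)$ is good for every $r<R_x$. Otherwise there would be $J$ annuli around $x$ that are not good, with gaps as large as we like. Enlarging them slightly gives an admissible $J$-tuple in the countable family which violates $({\rm S})_{J,\kappa}$ for large $h$. Now cover $M$ with finitely many balls $B_{R_x}(x)$, and apply Lemmas \ref{lemma compact} and \ref{lemma points}.
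\end{proof}

\subsection{Collapsed gaseous layers}\label{sec stacks}

\begin{lemma}[Stacks]\label{lemma stacks}
Consider a pair layered in $M$, with unit tensions and constant pressures $q_i\in[\La/2,\La]$. At a.e.\ point where a gaseous layer has zero thickness, let $i_0,\dots,i_m$ be the labels, in order, of the gaseous layers that touch the point. Then $m\ge2$, consecutive labels are different, the first and last of these layers have positive thickness there, and $q_{i_0},\dots,q_{i_m}$ is an arithmetic progression.

In particular, if the pressures are non-resonant, then $\mu_i=\H^n\llcorner\pa^*U_i$ for all $i$, and $\U$ is an equilibrium foam.
\end{lemma}

\begin{proof}
At a.e.\ such point, all the sheets through it have the same mean curvature $H_0$ for the upward normal. By (L2), the lower sheet of the collapsed layer gives $H_0\le\La/4$, and the upper one gives $H_0\ge-\La/4$. Since \eqref{free} would give $|H_0|\ge\La/2$, none of these sheets borders a liquid layer of positive thickness at the point. So the two outermost layers are gaseous, and \eqref{film} gives $i_{a-1}\ne i_a$ and $q_{i_{a-1}}-q_{i_a}=2H_0$.

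For non-resonant pressures this is impossible. Then a.e.\ point of an $i$-sheet lies on no other $i$-sheet, and has $U_i$ on exactly one side.
\end{proof}

\section{Min-max values are attained: Proof of Theorem \ref{thm minmax}}

We define critical points, show that their absence allows one to lower a family (Lemma \ref{lemma deform}), and prove that they are layered (Lemma \ref{lemma regular}).

Let $\Y$ be the completion of the space of clusters for $d$. Its elements are lists $y=(\U,V_1,\dots,V_N)$, where the $V_i$ are varifolds with $\mu_i:=\|V_i\|\ge\H^n\llcorner\pa^*U_i$. We view $\Y$ as a subset of a normed linear space. Diffeomorphisms act on $\Y$, and $\G$ is continuous with compact sublevel sets. We call $y$ {\bf stationary} if $\G$ has zero derivative at $y$ along every smooth flow.

Let $L\ge1+3^k\sup|\nabla^2\Psi|$. For a cluster $\U$ we set
\[
\J_\U(y)=\nabla\Psi(\xx(\U))\cdot b+L\,|b|^2\,,\qquad b=\xx(y)-\xx(\U)\,.
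\]
A {\bf $\de$-path from $\U$ in $A$} is a finite sequence of clusters $\U=\U^0,\dots,\U^m$, all equal to $\U$ outside a compact subset of $A$, with $d(\U^{l-1},\U^l)<\de$ and $\J_\U(\U^l)\le\de$ for all $l$. It is an {\bf $(\e,\de)$-descent} if $\J_\U(\U^m)\le-\e$. We say that $y$ is {\bf trapped} in $A$ if for every $\e>0$ there are $\de>0$ and a cluster $\U$ with $d(\U,y)<\e$ that has no $(\e,\de)$-descent in $A$. Set $J=2^{3^k}$. We call $y$ {\bf critical} if it is stationary, and trapped in at least one annulus of every admissible $J$-tuple.

\begin{lemma}[Deformation]\label{lemma deform}
Assume $W>\max_{\pa Q}\G\circ\gamma$, and let $\Z\subset\{\G=W\}$ be a compact subset of $\Y$ without critical points. Then there is $\beta>0$ with the following property. For every $\eta>0$ there is $\de>0$ such that, for every $\de$-family $\Phi$ with $\G\circ\Phi\le W+1$, there is an $\eta$-family $\Phi'$ with
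\[
\G\circ\Phi'\le\G\circ\Phi+\eta\ \mbox{ on }Q\,,\qquad\G\circ\Phi'\le\G\circ\Phi-\beta\ \mbox{ where }d(\Phi,\Z)\le\beta\,.
\]
\end{lemma}

\begin{proof}
{\it Step one}: We deal with the non-stationary part of $\Z$. Each stationary $y\in\Z$ has an admissible $J$-tuple and a number $\e_y>0$ such that every cluster within $\e_y$ of $y$ has $(\e_y,\de)$-descents in each of the $J$ annuli, for every $\de$. We may assume that $\gamma(\pa Q)$ is farther than $2\e_y$ from $y$. Cover the stationary points of $\Z$ with finitely many open balls of radii $\e_y/4$ centered at such points. Let $\e$ be the least of these $\e_y$, and let $\Z_1$ be the compact part of $\Z$ left uncovered.

By compactness there are fields $X_l$ and continuous functions $\psi_l\ge0$ on $\Y$, finitely many, with these properties. Each $\psi_l$ has compact support disjoint from $\gamma(\pa Q)$. On that support, the derivative of $\G$ along $X_l$ is at most $-2$. The sum $\psi=\sum_l\psi_l$ is at most $1$, and equals $1$ near $\Z_1$. Let $Ty$ be the image of $y$ under the flow of $\sum_l\psi_l(y)X_l$ at a small time $t_0$. Then $T$ is uniformly continuous, maps clusters to clusters, and satisfies
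\[
d(Ty,y)<\e/4\,,\qquad\G(Ty)\le\G(y)-t_0\,\psi(y)\,.
\]
Choose $\beta<\min\{t_0,\e\}/4$ so that $\psi=1$ within distance $\beta$ of $\Z_1$. Set $\Phi_1=T\circ\Phi$.

\medskip

\noindent{\it Step two}: We insert the descents. Below, ${\rm o}(1)\to0$ as $\de\to0^+$, uniformly in $\Phi$ and $z\in Q$. Take the vertices $z_a$ of a cubical grid on $Q$ of mesh $s$, and let $Q_a=\{z\in Q:|z-z_a|_\infty<s\}$. For $s$ small, each $\Phi_1(Q_a)$ has diameter ${\rm o}(1)$. Each $Q_a$ meets fewer than $3^k$ of the others. Pick continuous $\chi_a:Q\to[0,1]$ with compact support in $Q_a$, such that the sets $\{\chi_a=1\}$ cover $Q$.

Call $a$ active if $\U_a=\Phi_1(z_a)$ is within $\e_y$ of one of the chosen centers $y$, and give it the $J$-tuple of that $y$. Active cubes do not meet $\pa Q$ when $\de$ is small. By Lemma \ref{lemma annuli} we can select an annulus $A_a$ from each tuple, so that the enlarged annuli $A_a'$ of intersecting active cubes are disjoint. Let $\U_a^0,\dots,\U_a^{m_a}$ be an $(\e,\de)$-descent from $\U_a$ in $A_a$.

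Fix $z\in Q$, and let $a$ range over the active indices with $z\in Q_a$. If there are none, set $\Phi'(z)=\Phi_1(z)$. Otherwise, Lemma \ref{lemma paste} gives a cluster within ${\rm o}(1)$ of $\Phi_1(z)$ that equals $\U_a$ in each $A_a$. We define $\Phi'(z)$ by replacing it, in each $A_a$, with $\U_a^{l_a(z)}$, where $l_a(z)=\lfloor m_a\chi_a(z)\rfloor$. In the linear space containing $\Y$,
\[
\Phi'(z)=\Phi_1(z)+\sum_a\big(\U_a^{l_a(z)}-\U_a\big)+{\rm o}(1)\,.
\]
Each $l_a$ locally oscillates by at most $1$, so $\Phi'$ is an ${\rm o}(1)$-family. The increments $b_a=\xx(\U_a^{l_a(z)})-\xx(\U_a)$ are bounded, because $\J_{\U_a}\le\de$ along the descent. Moreover $|\sum b_a|^2\le3^k\sum|b_a|^2$. Taylor's formula and the choice of $L$ give
\[
\G(\Phi'(z))\le\G(\Phi_1(z))+\sum_a\J_{\U_a}\big(\U_a^{l_a(z)}\big)+{\rm o}(1)\,.
\]
Each term of the sum is at most $\de$, which proves the first inequality of the lemma. If $\Phi(z)$ is within $\beta$ of $\Z_1$, then step one has gained $t_0$. If it is within $\beta$ of $\Z\setminus\Z_1$, then an index with $\chi_a(z)=1$ is active, and its term is at most $-\e$. This proves the second inequality.
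\end{proof}

\begin{lemma}[Regularity]\label{lemma regular}
If $y$ is trapped in $A$, then its pair is $\kappa$-stable in $A$, with tensions $\sigma_i(\xx(y))$, pressures $\pi_i(\xx(y))$, and $\kappa=\kappa(n,N,L)$. If $y$ is critical, then its pair has property $({\rm S})_{J,\kappa}$ and is layered in $M$.
\end{lemma}

\begin{proof}
{\it Step one}: We construct penalized replacements. Fix smooth functions $\phi_l$, $l\ge1$, with dense span in $C^0(M)$, with $\|\phi_l\|_{C^2}\le2^{-l}$, and with $\phi_1$ a positive constant. Define
\[
\Pi(y')=\Big(\int\phi_l\,d\mu_i'\,,\ \int_{U_i'}\phi_l\Big)_{i,l}\in\ell^2\,.
\]
Given a small $\e>0$, take $\de$ and $\U$ from the definition of trapped. Let $\mathcal T$ be the set of endpoints of $\de$-paths from $\U$ in $A$, so that $\J_\U>-\e$ on $\mathcal T$. We minimize over $\mathcal T$ the function
\[
\I=\J_\U+\|\Pi-\Pi(\U)\|^2\,.
\]
Since $\I(\U)=0$, there is a minimizing sequence $\U^h$ with $\I\le0$. Its masses are bounded, so we may assume $\U^h\to y^*\in\Y$. Then
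\begin{equation}\label{close}
\|\Pi(y^*)-\Pi(\U)\|^2\le\e\,.
\end{equation}
Hence $(\U^*,\mm^*)$ converges weakly to the pair of $y$ as $\e\to0^+$. As $\I$ is a quadratic polynomial,
\begin{equation}\label{expand}
\I(y')-\I(y^*)=\sum_i\int w_i\,d(\mu_i'-\mu_i^*)-\sum_i\int q_i\,(1_{U_i'}-1_{U_i^*})+\mathcal R(y')\,,
\end{equation}
where $\mathcal R(y')=L\,|\xx(y')-\xx(y^*)|^2+\|\Pi(y')-\Pi(y^*)\|^2$. By \eqref{close}, $w_i\to\sigma_i(\xx(y))$ and $q_i\to\pi_i(\xx(y))$ in $C^2(M)$. In particular $w_i\ge1/2$ and $q_i>0$ for small $\e$. By Lemma \ref{lemma compact}, it suffices to show that $(\U^*,\mm^*)$ is $\kappa$-stable in $A$ for these coefficients. In steps two to four $\e$ is fixed, and constants may depend on it.

We shall use the following comparison property:
\begin{equation}\label{compare}
\begin{split}
&\mbox{if a cluster $\U'$ equals $\U^h$ outside a compact subset of $A$}\\
&\mbox{and $d(\U',\U^h)<\de$, then $\I(\U')\ge\I(y^*)$.}
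\end{split}
\end{equation}
Indeed, either $\J_\U(\U')\le\de$ and $\U'\in\mathcal T$, or $\I(\U')>\de>\I(y^*)$.

\medskip

\noindent{\it Step two}: We derive stability and local minimality. Apply \eqref{compare} to $\vphi_t(\U^h)$, for a flow with compact support in $A$. It follows that $t\mapsto\I((\vphi_t)_\#y^*)$ has a local minimum at $t=0$. The second derivative gives \eqref{stable} for the varifolds $V_i^*$, the right-hand side accounting for $\mathcal R$. The first derivative, together with $\mu_i^*\ge\H^n\llcorner\pa^*U_i^*$, shows that $\sum_iw_iV_i^*$ has bounded mean curvature in $A$. By (F1), $\mu^*(B_r(x))\le C\,r^n$, locally uniformly in $A$.

Let $\U'$ be a cluster equal to $\U^*$ outside a compact subset of $B_r(x)$, with total perimeter at most $C'r^n$ in $B_{2r}(x)$. By Lemma \ref{lemma paste} we can paste $\U'$ into $\U^h$ along a set $G$ with $B_r(x)\subset G\cc B_{2r}(x)$. If $r$ is small, the resulting clusters are within $\de$ of $\U^h$ for large $h$. Their limit $y'$ equals $\U'$ in $G$ and $y^*$ elsewhere, and $\I(y')\ge\I(y^*)$ by \eqref{compare}.

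First take $\U'=\U^*$, and set $e=\mu^*(G)-\sum_iP(U_i^*;G)\ge0$. Then \eqref{expand} gives $e/2\le C\,e^2$, so $e=0$ for small $r$. Thus $\mu_i^*=\H^n\llcorner\pa^*U_i^*$ in $A$. By Reshetnyak's continuity theorem, $V_i^*$ is the varifold of $\pa^*U_i^*$ in $A$.

For a general $\U'$ we have $\mathcal R(y')\le C\,r^{2n}$, and \eqref{expand} gives
\begin{equation}\label{almost}
\sum_iw_i(x)\,\big(P(U_i')-P(U_i^*)\big)\ge-C\,r^{n+1}\,.
\end{equation}
The perimeter bound on $\U'$ can be dropped, since \eqref{almost} is trivial when it fails and $C'$ is large.

\medskip

\noindent{\it Step three}: We show that each chamber has $C^1$ boundary in $A$. Let $F\Delta U_i^*\cc B_r(x)$, and set
\[
t=P(F)-P(U_i^*)\,,\qquad t_j=P(U_j^*\setminus F)-P(U_j^*)\quad(j\ne i)\,,\qquad F'=F\setminus\bigcup_{j\ne i}U_j^*\,.
\]
Changing one chamber at a time in \eqref{almost} gives $t_j\ge-Cr^{n+1}$ and $P(F')\ge P(U_i^*)-Cr^{n+1}$. Now remove the sets $U_j^*$ from $F$ one by one, using each time the inequality $P(X\setminus Y)+P(Y\setminus X)\le P(X)+P(Y)$. We find
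\[
\sum_{j\ne i}t_j\le P(F)-P(F')\le t+C\,r^{n+1}\,.
\]
Finally, \eqref{almost} for the cluster made of $F$ and the sets $U_j^*\setminus F$ gives
\[
-C\,r^{n+1}\le w_i(x)\,t+\sum_{j\ne i}w_j(x)\,t_j\le\big(w_i(x)+\max_jw_j(x)\big)\,t+C\,r^{n+1}\,.
\]
Hence $t\ge-Cr^{n+1}$, and (F3) applies.

\medskip

\noindent{\it Step four}: We show that $(\U^*,\mm^*)$ is layered in $A$. A point of $A$ lies on at most two boundaries $\pa U_i^*$. Near a point on just one, all variations of that boundary are allowed, and they give \eqref{free} and $W^{2,s}$ regularity. Near a point on two, we have $U_i^*=\{z<u\}$ and $U_j^*=\{z>v\}$, where $i\ne j$ and $u\le v$ are $C^1$.

We are allowed to lower $u$, to raise $v$, and to make any small variation supported in $\{u<v\}$. The first variation of \eqref{expand} in the direction $\zeta$ for $u$ differs from $\langle\M u,w_i\zeta\rangle$ by at most $C\int|\zeta|$, and likewise for $v$. Hence
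\begin{equation}\label{onesided}
\M u\le C\,,\qquad\M v\ge-C\,,\qquad|\M u|+|\M v|\le C\ \mbox{ on }\{u<v\}\,.
\end{equation}
Let $f=v-u$ and $\zeta\ge0$. Let $\chi$ be smooth and non-decreasing, with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. Testing \eqref{linear} with $\zeta\,\chi(f/s)$ gives
\[
\int\chi\Big(\frac fs\Big)\big(\mathbf a\nabla f\cdot\nabla\zeta+\mathbf b\cdot\nabla(f\zeta)+\mathbf cf\zeta\big)+\int\frac\zeta s\,\chi'\Big(\frac fs\Big)(\mathbf a\nabla f+f\,\mathbf b)\cdot\nabla f\le C\int\zeta\,.
\]
Let $s\to0^+$. The first integral tends to $\langle\M v-\M u,\zeta\rangle$, since $\nabla f=0$ on $\{f=0\}$. In the second, the term with $\mathbf a$ is non-negative, and the term with $\mathbf b$ tends to zero by dominated convergence. So $\M v-\M u\le C$. By \eqref{onesided}, $\M u$ and $\M v$ are bounded, and $u,v\in W^{2,s}_{\rm loc}$ for all $s<\infty$.

Equation \eqref{free} holds on $\{u<v\}$. On $\{u=v\}$ the derivatives of $u$ and $v$ agree a.e.\ up to second order, so the joint variation $(u+t\zeta,v+t\zeta)$ gives \eqref{film}. These local descriptions are determined by $\U^*$, hence compatible. This proves the first assertion of the lemma.

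\medskip

\noindent{\it Step five}: If $y$ is critical, the first assertion gives property $({\rm S})_{J,\kappa}$. By stationarity, $\sum_i\sigma_iV_i$ has bounded mean curvature in $M$, so $\mu(B_r(x))\le\Theta r^n$ by (F1). We conclude by applying Lemma \ref{lemma global} to a constant sequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm minmax}]
By Lemma \ref{lemma regular}, it suffices to find a critical point in $\Z=\{\G=W\}$. Suppose there is none, and take $\beta$ from Lemma \ref{lemma deform}. By compactness there is $s\in(0,\min\{1,\beta/2\})$ such that every $y$ with $|\G(y)-W|\le s$ is within $\beta$ of $\Z$. For every $\de$ there is a $\de$-family with $\G\circ\Phi\le W+s$. Hence for every $\eta<s/2$ there is an $\eta$-family with $\G\circ\Phi'\le W-s/2$. This contradicts the definition of $W$.
\end{proof}

\section{Existence of foams: Proof of Theorems \ref{thm equal} and \ref{thm prescribed}}

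Steps one to three are common to both theorems, and produce a layered pair with every $\mu_i\ne0$. Step four proves Theorem \ref{thm prescribed}. Step five discards the collapsed layers when the pressures are equal, step six treats positive Ricci curvature, and step seven finds the Plateau borders. We set $\La=\max p_i$; in Theorem \ref{thm equal}, $p_i=\La$ and $\omega=0$. Constants $C$ and $C_1$ depend only on $(M,g)$.

\begin{proof}[Proof of Theorems \ref{thm equal} and \ref{thm prescribed}]
{\it Step one}: We construct a continuous family $\gamma$ on $Q=[0,1]^{N-1}$ with $E=\emptyset$ and $\F\le C\,N^{1/(n+1)}$, such that
\begin{equation}\label{faces}
U_i=\emptyset\ \mbox{ if }z_i=0\,,\qquad U_N=\emptyset\ \mbox{ if }z_i=1\,.
\end{equation}
Fix a smooth triangulation of $M$. Cut each simplex, in its affine coordinates, with a cubical grid of mesh $N^{-1/(n+1)}$. This gives convex cells $T_1,\dots,T_m$ with $m\le CN$. For $i<N$ and $a\le m$, choose an affine function $g_{i,a}$ mapping $T_a$ onto $[0,1]$. We require that, in each cell, the level hyperplanes for different $i$ be parallel neither to each other nor to a face. Define $f_i=(a-1+g_{i,a})/m$ on $T_a$, and define $\gamma(z)$ by
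\[
U_i=\{f_i<z_i\}\setminus\bigcup_{j<i}\{f_j<z_j\}\quad(i<N)\,,\qquad U_N=M\setminus\bigcup_{i<N}U_i\,.
\]
Then \eqref{faces} holds up to null sets. The boundaries lie in the faces of the cells and in at most $N-1$ hyperplane sections of cells, so $\F\le CN\cdot N^{-n/(n+1)}$. Since the hyperplanes involved are not parallel, the part of $\pa^*U_i$ in each face or section varies continuously in measure with $z$. Thus $\gamma$ is continuous for $d$.

\medskip

\noindent{\it Step two}: We define the energies and bound their widths. For $\tau\in[0,1]$, let
\[
\mathcal E_\tau=\mu(M)+\La\,|E|+\sum_i\Big((\La-p_i)\,|U_i|+\frac\tau2\,|U_i|^2\Big)\,.
\]
By step one, $\mathcal E_\tau\circ\gamma\le\Gamma:=C_1\,(N^{1/(n+1)}+\omega)$. If the constant in the two theorems is large enough, then $\La\ge1$, $\La|M|\ge14\,\Gamma$, and $p_i-|M|\ge\La/2$ for all $i$.

Choose $\eta_0\in(0,c_0\La^{-n})$ smaller than the perimeter of every set $U$ with $|U|\ge|M|/3N$ and $|M\setminus U|\ge|M|/3N$. Let $\xi$ be smooth and non-decreasing, with $\xi(0)=0$ and $\xi=1$ on $[\eta_0,\infty)$. We set
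\[
\G_t=\mathcal E_\tau-t\,\Xi\,,\qquad\Xi=1-\prod_i\xi(\mu_i(M))\,,\qquad t\in[2\Gamma,7\Gamma]\,.
\]
These energies are of the form considered in Theorem \ref{thm minmax}, with $\sigma_i\ge1$ and $\pi_i=p_i-\tau|U_i|\in[\La/2,\La]$. The constant $L$ can be chosen independent of $t$ and $\tau$. The width $W(t)$ of $\G_t$ is non-increasing in $t$, and we claim that
\begin{equation}\label{width}
\max_{\pa Q}\G_t\circ\gamma\le-\Gamma<0\le W(t)\le\Gamma\,.
\end{equation}
The first inequality holds because $\Xi=1$ on $\gamma(\pa Q)$. Only $W(t)\ge0$ requires proof. Given a $\de$-family, a partition of unity approximates the functions $|U_i|-|U_N|$, $i<N$, within $\de$ by continuous functions $g_i$ on $Q$. By \eqref{faces}, the Poincar\'e--Miranda theorem applies to the functions $g_i+\de\,(2z_i-1)$. It gives a cluster of the family whose volumes differ by at most $4\de$. If its liquid has $|E|\ge|M|/2$, then $\G_t\ge\La|M|/2-7\Gamma\ge0$. Otherwise, for small $\de$, all its volumes exceed $|M|/3N$. Then $\Xi=0$, and again $\G_t\ge0$.

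\medskip

\noindent{\it Step three}: We find a pair $(\U^\tau,\mm^\tau)$, layered in $M$ with unit tensions and pressures $p_i-\tau|U_i^\tau|$, such that
\begin{equation}\label{solution}
\mathcal E_\tau\le\Gamma\,,\qquad\mu_i^\tau(M)\ge c_0\,\La^{-n}\quad\forall i\,,
\end{equation}
and having property $({\rm S})_{J,\kappa}$ with $\kappa$ independent of $\tau$.

By \eqref{width} there is $t\in(2\Gamma,7\Gamma)$ at which $W$ is differentiable with $W'(t)>-1/4$. We claim that $\Z=\{\G_t=W(t)\,,\ \Xi\le1/2\}$ contains a critical point of $\G_t$. Suppose not, and take $\beta$ from Lemma \ref{lemma deform}. For small $s>0$ and every $\de$, there is a $\de$-family on which
\[
\G_t+s\,\Xi=\G_{t-s}\le W(t-s)+s/8\le W(t)+3s/8\,.
\]
Its clusters with $\G_t\ge W(t)-s/8$ therefore have $\Xi\le1/2$. By compactness they are within $\beta$ of $\Z$, provided $s<\beta$ is fixed small enough. Lemma \ref{lemma deform} then gives, for every $\eta<s/16$, an $\eta$-family with $\G_t\le W(t)-s/16$. This contradiction proves the claim.

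By Lemma \ref{lemma regular}, the critical point is layered in $M$. Since $\Xi\le1/2$, no $\mu_i$ is zero. The tensions are constants not smaller than $1$, and the pressures lie in $(0,\La]$, so (L2) gives $|H|\le\La$. By \eqref{mass}, $\mu_i(M)\ge c_0\La^{-n}>\eta_0$ for all $i$. Hence $\Xi$ vanishes near this point, all the tensions equal $1$, and $\mathcal E_\tau=W(t)\le\Gamma$.

\medskip

\noindent{\it Step four}: If the pressures are non-resonant, take $\tau=0$. By Lemma \ref{lemma stacks}, $\U^0$ is an equilibrium foam with $P(U_i^0)=\mu_i^0(M)>0$ for all $i$. Together with \eqref{solution}, this proves Theorem \ref{thm prescribed}. From now on $p_i=\La$ for all $i$.

\medskip

\noindent{\it Step five}: Let $(\U,\mm)$ be any pair layered in $M$, with unit tensions and all pressures $\La$, that satisfies \eqref{solution} with $\tau=0$. Step three provides one. We show that $\U$ is an equilibrium foam satisfying (i) and (ii).

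Every sheet has $H\in\{0,\La\}$ a.e. By \eqref{mp}, in each coordinate neighborhood the thickness of a gaseous layer is either positive or identically zero. In the second case its two sheets have opposite and non-negative mean curvatures, so they are minimal. Then \eqref{free} fails on them, so the adjacent liquid layers vanish identically. Repeating the argument with the next layers, we reach gas of positive thickness on both sides. Thus the collapsed gaseous layers form a closed, smooth, embedded minimal hypersurface $S_0$, possibly empty, and $\spt\mu=S_0$ near $S_0$.

Near a point of $S_0$, the cluster $\U$ is either a single chamber, or two chambers separated by a minimal film. Away from $S_0$, all gaseous layers have positive thickness, so $\mu_i=\H^n\llcorner\pa^*U_i$ there by (L2). Hence $\U$ is an equilibrium foam, and (i) follows from \eqref{solution}. If $\H^n(\pa^*U_i\cap\pa^*E)=0$, then all the $i$-sheets of the pair are minimal, and $\mu_i(M)\ge c_0$ by \eqref{mass}. This happens for at most $\Gamma/c_0$ indices, which proves (ii).

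\medskip

\noindent{\it Step six}: Assume $\Ric>0$. We construct a pair as in step five with all $|U_i|>0$.

For $\tau>0$, all the $U_i^\tau$ have positive volume. Indeed, suppose $|U_l^\tau|=0$. Since $\mu_l^\tau\ne0$, there is a collapsed layer with label $l$ and pressure $\La$. The two outer layers in Lemma \ref{lemma stacks} belong to chambers of positive volume, so their pressures are less than $\La$. This is impossible in an arithmetic progression.

Let $\tau\to0^+$ along a sequence on which the chamber of least volume has a fixed label $l$. By (F1), \eqref{solution} and Lemma \ref{lemma global}, we may assume that the pairs converge to a pair $(\U,\mm)$ as in step five, sheetwise outside a finite set $Z$. It suffices to show that $|U_l|>0$. If not, the $l$-sheets of the limit form a non-empty, closed, smooth minimal hypersurface $S$. Let $\widetilde S$ be its two-sided double cover, and let $S_r$ be the part of $\widetilde S$ at distance more than $r$ from $Z$. For small $r$, the components of $S_r$ correspond to those of $\widetilde S$. Points have zero capacity, as $n\ge2$. So we can fix a small $r$ such that each component of $S_r$ carries a compactly supported smooth $\vphi$ with
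\begin{equation}\label{unstable}
\int|\nabla\vphi|^2<\int\big(|{\rm II}|^2+\Ric(\nu,\nu)\big)\,\vphi^2\,.
\end{equation}

Use Fermi coordinates over $\widetilde S$. For small $\tau$, the set $U_l^\tau$ consists, over each component of $S_r$, of layers $\{u<z<v\}$ with $u,v\to0$ in $C^1$. The functions are globally defined there, because the $l$-sheets can be ordered by height. These layers contain all of $U_l^\tau$ outside the $2r$-neighborhood of $Z$. The chamber $U_l^\tau$ has the highest pressure, so $H\ge0$ on its sheets, that is, $\M u\le0\le\M v$. By \eqref{mp}, each of its layers, anywhere in $M$, has locally either positive or identically zero thickness.

The sheets bounding the layers of positive thickness thus form a varifold with mean curvature at most $\La$. It is non-zero, since $|U_l^\tau|>0$. If $r$ was chosen small in terms of $\La$ and $Z$, the first variation along radial fields shows that it is not supported in the $2r$-neighborhood of $Z$. Hence one of the layers has $f=v-u>0$ over a component of $S_r$, which we may assume independent of $\tau$. Testing \eqref{linear} with $\zeta=\vphi^2/f$, and using $\mathbf a\nabla f\cdot\nabla\zeta\le\mathbf a\nabla\vphi\cdot\nabla\vphi$, we obtain
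\[
0\le\int\mathbf a\nabla\vphi\cdot\nabla\vphi+\mathbf b\cdot\nabla(\vphi^2)+\mathbf c\,\vphi^2\,.
\]
As $\tau\to0^+$ we have $\mathbf a\to{\rm Id}$, $\mathbf b\to0$ and $\mathbf c\to-|{\rm II}|^2-\Ric(\nu,\nu)$, uniformly. This contradicts \eqref{unstable}.

Thus all $N$ chambers are non-empty. If $|E|=0$, then $K$ is a closed embedded minimal hypersurface. It is connected by Frankel's theorem \cite{Fr}, so $M\setminus K$ has at most two components and $N\le2$. This proves (iii).

\medskip

\noindent{\it Step seven}: We prove (iv). Suppose that $|E|>0$ and that there are no Plateau borders. Then $H=\La$ on all sheets near $\cl E$, and $H=0$ on the others. So the sheets are smooth. The metric completion of each component $G$ of a chamber is a compact manifold, and each of its boundary components has $H\equiv\La$ or $H\equiv0$.

Let $\Sigma$ be a boundary component of $G$ with $H\equiv\La$. As $\La$ is large compared with the curvature of $M$, the comparison theorem of \cite{HK} shows that inward normal geodesics from $\Sigma$ reach a focal point within length $C/\La$, and that the normal exponential map has Jacobian at most $1$ until then. If $G$ had other boundary components, a shortest geodesic from $\Sigma$ to them would have length at most $C/\La$. Its second variation, summed over parallel normal fields, would be at most $-\La+C/\La<0$, which is impossible. So $\pa G=\Sigma$, and $|G|\le C\,\H^n(\Sigma)/\La$.

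The union of $\cl E$ and of all these $G$ is then non-empty, open and closed, so it is $M$. Therefore $\La|M|\le\La|E|+C\,\F(\U)\le C\,\Gamma$. This is false if the constant in the theorem is large enough.
\end{proof}

\section{Convergence to dry films: Proof of Theorem \ref{thm dry}}

The mean curvatures are unbounded along the sequence. We restore stationarity by adding the pressure of the liquid as a diffuse varifold.

\begin{proof}[Proof of Theorem \ref{thm dry}]
Let $\varsigma_x$ be the invariant probability measure on the $n$-planes of $T_xM$. The $\varsigma_x$-average of the tangential divergence of $X$ is $\frac n{n+1}\Div X(x)$. Set
\[
I_h=\frac{n+1}n\,\La_h\,(\H^{n+1}\llcorner E_h)\otimes\varsigma_x\,,\qquad\widetilde V_h=\sum_iV_i^h+I_h\,.
\]
By \eqref{EL}, the first variation of $\widetilde V_h$ is $\La_h\int_{M\setminus E_h}\Div X+\La_h\int_{E_h}\Div X=0$. The masses are bounded. So, along a subsequence, $\widetilde V_h$ converges to a stationary varifold $V$, and $I_h\to\alpha\otimes\varsigma_x\le V$ for a measure $\alpha$ on $M$.

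Let $x\in K_h\cup E_h$. The ball $B_{1/\La_h}(x)$ is contained in $E_h$, or it meets a sheet. In both cases $\|\widetilde V_h\|(B_{2/\La_h}(x))\ge c\,\La_h^{-n}$; in the second we use (F1) and $|H|\le\La_h$. Applying (F1) to $\widetilde V_h$, we get
\[
\|\widetilde V_h\|(B_r(x))\ge c\,r^n\qquad\mbox{for }2/\La_h\le r\le R_0\,.
\]
Hence $V\ne0$, $K_h\cup E_h\to\spt V$ in Hausdorff distance, and $V$ has positive density on its support. By (F1), $V$ is rectifiable, so it charges a single plane over a.e.\ point. This forces $\alpha=0$. Therefore $\La_h|E_h|\to0$ and $\sum_iV_i^h\to V$.
\end{proof}

\appendix

\section{Pasting clusters and selecting annuli}

\begin{lemma}\label{lemma paste}
Let $A\cc A'$ be open sets.
\begin{enumerate}
\item[(i)] Let clusters $\U^h$ and $\mathbf T^h$ converge in $\Y$ to $y$ and $y'$, whose chambers agree in $A'\setminus A$. Then there is a smooth open set $G$ with $A\subset G\cc A'$ such that, along a subsequence, the clusters equal to $\U^h$ in $G$ and to $\mathbf T^h$ outside $G$ converge to the element equal to $y$ in $G$ and to $y'$ outside $G$.
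\item[(ii)] For all $\Theta,\eta>0$ there is $\de>0$ with the following property. If $\F(\U),\F(\mathbf T)\le\Theta$ and $d(\U,\mathbf T)<\de$, then some cluster within $\eta$ of $\mathbf T$ equals $\U$ in $A$, and equals $\mathbf T$ outside a compact subset of $A'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $f\in C^\infty_c(A')$ with $f=1$ on $A$. Almost every $s\in(0,1)$ is a regular value whose level set is negligible for all the perimeter measures involved and for their limits. By the coarea formula, along a subsequence, almost every $s$ also satisfies $\H^n(\{f=s\}\cap(U_i^h\Delta T_i^h))\to0$. Let $G=\{f>s\}$. The boundary of a pasted chamber consists of $G\cap\pa^*U_i^h$, of $\pa^*T_i^h\setminus G$, and of this vanishing piece. This proves (i). Statement (ii) follows from (i) by compactness.
\end{proof}

The next lemma is Pitts' selection of annuli \cite{Pi,CD}. The enlargement of $A=A(x;r,R)$ is $A'=A(x;r/2,2R)$.

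\begin{lemma}\label{lemma annuli}
Suppose that each vertex of a finite graph of degree at most $D$ is given an admissible $2^D$-tuple. Then one annulus can be selected at each vertex, so that the enlargements selected at adjacent vertices are disjoint.
\end{lemma}

\begin{proof}
We process the edges one at a time, halving the tuples at both ends. At one end, the enlargements of the inner half lie in a ball $B_r(x)$, and those of the outer half lie outside $B_{25r}(x)$. The same holds at the other end for a ball $B_{r'}(x')$, and we may assume $r\le r'$. If the two balls are disjoint, keep both inner halves. Otherwise $B_r(x)\subset B_{3r'}(x')$, and we keep the inner half at $x$ and the outer half at $x'$. Each tuple is halved at most $D$ times, so at least one annulus is left at every vertex.
\end{proof}

\end{document}
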